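# The Berge–Füredi–Meyniel conjecture for hypergraphs with no edges of size two

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the 1980s, Berge, Füredi and Meyniel conjectured that a linear hypergraph without singleton edges can be properly edge-coloured with $q$ colours whenever every vertex has fewer than $q$ neighbours. This statement contains both Vizing's theorem and the Erdős–Faber–Lovász conjecture. We prove it for all large $q$ when there are no edges of size two, and more generally when the maximum degree is at most $(1-\varepsilon)q$. The number of vertices and the sizes of the edges are unrestricted. The bound holds for list colouring, and projective planes attain it. It follows that the conjecture is true for all uniform hypergraphs when $q$ is large. We also confirm a related conjecture of Faber for all but finitely many values of the rank and the maximum degree.

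## 1. Introduction

Vizing's theorem [17] determines the chromatic index of a graph to within one from local information alone: if every closed neighbourhood has at most $q$ vertices, then $q$ colours suffice. The Erdős–Faber–Lovász conjecture gives the same bound for linear hypergraphs under a global hypothesis, namely that there are at most $q$ vertices altogether. It was proved for large $q$ by Kang, Kelly, Kühn, Methuku and Osthus [11], who went on to treat hypergraphs of bounded codegree [12]. Here we adapt their method of ordering large edges to the local hypothesis.

### 1.1. Extending Vizing's theorem

A hypergraph $\mathcal H$ is *linear* if any two of its edges share at most one vertex. Its *chromatic index* $\chi'(\mathcal H)$ is the least number of colours in a colouring of the edges in which intersecting edges get different colours. Let $N[v]$ consist of $v$ and all vertices that share an edge with $v$, and put $q(\mathcal H):=\max_v|N[v]|$.

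**Conjecture 1.1** (Berge [1], Füredi [8], Meyniel). *Every linear hypergraph $\mathcal H$ with no edge of size one satisfies $\chi'(\mathcal H)\le q(\mathcal H)$.*

Füredi [8] proved this for intersecting hypergraphs, and [11] covers the case where $\mathcal H$ has exactly $q(\mathcal H)$ vertices and this number is large. Kahn's argument [9] adapts to give the bound $(1+o(1))q(\mathcal H)$. Bretto, Faisant and Hennecart [3] proved the conjecture when all edges have size at least $\sqrt{q(\mathcal H)}$, and they singled out the uniform case for further study. For large $q(\mathcal H)$ we settle that case, and we replace $\sqrt{q(\mathcal H)}$ by $3$.

**Theorem 1.2.** *There exists $q_0$ such that Conjecture 1.1 holds whenever $q(\mathcal H)\ge q_0$ and $\mathcal H$ is uniform or has no edge of size two.*

The bound is sharp. A projective plane of order $k$ has $k^2+k+1$ pairwise intersecting edges, and $q(\mathcal H)=k^2+k+1$.

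### 1.2. The dual setting

Let $G_1,\dots,G_m$ be complete graphs, any two of which share at most one vertex. Form a hypergraph $\mathcal H$ on $\{1,\dots,m\}$ with an edge $\{i:x\in V(G_i)\}$ for each vertex $x$ of $\bigcup_iG_i$. Then $\mathcal H$ is linear and its line graph is $\bigcup_iG_i$. The degree of $i$ is $|V(G_i)|$, and $N[i]$ indexes the cliques that meet $G_i$. Thus the Erdős–Faber–Lovász conjecture limits the total number of cliques, whereas Conjecture 1.1 only limits how many of them any one clique meets.

### 1.3. New results

The *list chromatic index* $\chi'_\ell(\mathcal H)$ is the least $q$ such that the edges can be properly coloured from any assignment of lists of size $q$. The list chromatic number $\chi_\ell$ of a graph is defined analogously. We write $\Delta(\mathcal H)$ for the largest number of edges containing one vertex. Our main result is as follows.

**Theorem 1.3.** *For every $\varepsilon>0$ there exists $q_0$ such that the following holds for all integers $q\ge q_0$. If $\mathcal H$ is a linear hypergraph with $q(\mathcal H)\le q$ and $\Delta(\mathcal H)\le(1-\varepsilon)q$, then $\chi'_\ell(\mathcal H)\le q$.*

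The closest earlier result is the linear case of the main theorem of [12], which gives this bound when $\mathcal H$ has at most $q$ vertices. Theorem 1.3 also confirms, under the degree condition and for large $q$, the list version of Conjecture 1.1 proposed by Faber [6]. By Section 1.2, it has the following dual form.

**Corollary 1.4.** *Let $\varepsilon>0$ and let $q$ be sufficiently large. Suppose that $G_1,\dots,G_m$ are complete graphs on at most $(1-\varepsilon)q$ vertices each, that any two share at most one vertex, and that each meets fewer than $q$ of the others. Then $\chi_\ell(\bigcup_iG_i)\le q$.*

We do not prove Conjecture 1.1 in full. For large $q=q(\mathcal H)$, the case we leave is that in which some vertex lies in $(1-o(1))q$ edges of size two. Removing the degree condition from Theorem 1.3 in this case would prove Vizing's conjecture $\chi'_\ell(G)\le\Delta(G)+1$ for all graphs of large maximum degree.

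Faber [5, Conjecture C4] also proposed a Brooks-type bound in terms of the rank $r\ge3$ (the largest size of an edge) and the maximum degree $D$. For $D\le r$ it comes from Brooks' theorem. For $D>r$ it asserts that $(r-1)D$ colours suffice. Faber proved this when $r\ge C$ and $D\ge C(r-1)$, for an absolute constant $C$, and Kahn's theorem [10] gives it when $r$ is fixed and $D$ is large. We prove it, for lists, for all but finitely many pairs $(r,D)$.

**Theorem 1.5.** *There exists $q_0$ such that the following holds for all integers $D>r\ge3$ with $(r-1)D\ge q_0$. Every linear hypergraph $\mathcal H$ of rank at most $r$ with $\Delta(\mathcal H)\le D$ satisfies $\chi'_\ell(\mathcal H)\le(r-1)D$.*

This identifies the extremal uniform hypergraphs.

**Corollary 1.6.** *Let $\mathcal H$ be an $r$-uniform linear hypergraph with $r\ge3$ and $q(\mathcal H)$ larger than an absolute constant. Then $\chi'_\ell(\mathcal H)=q(\mathcal H)$ if and only if $\Delta(\mathcal H)=r$ and some component of $\mathcal H$ is a projective plane of order $r-1$.*

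### 1.4. Organisation of the paper

Section 2 fixes notation and Section 3 outlines the argument. Section 4 states two lemmas for colouring large edges, develops the tools for both, and proves the second. The first, which covers the sizes at which projective planes occur, is proved in Section 5. Section 6 contains the proofs of Theorems 1.2, 1.3 and 1.5, and Section 7 that of Corollary 1.6.

## 2. Notation

Hypergraphs are finite, and edges are non-empty. Edges of size one may be repeated. The *neighbours* of an edge $e$ are the other edges that meet it, and $N(e)$ is the set of these. The *weight* of $f\in N(e)$, as seen from $e$, is
$$w_e(f):=\frac{|f|-1}{|e|}.$$

To prove Theorems 1.3 and 1.5 together, call a pair $(\mathcal H,q)$ *admissible* if $\mathcal H$ is linear, $\Delta(\mathcal H)\le q$, and one of the following holds.

- **(A1)** $q(\mathcal H)\le q$. In this case put $n:=q$.
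- **(A2)** $\mathcal H$ is $r$-uniform with $r^2-1\le q$, and $q(\mathcal H)\le q+1$. In this case put $n:=q+1$.

In Sections 4 and 5, $(\mathcal H,q)$ is admissible, $q$ exceeds an absolute constant, and every edge $e$ has a list $L(e)$ of exactly $q$ colours. We put
$$\lambda:=\ln q,\qquad \delta:=\lambda^{-3},\qquad \mu:=10^{-9}.$$

All partial colourings are proper and use the lists. Given one, let $c(e)$ be the number of coloured neighbours of $e$. Let $A(e)$ be the set of colours in $L(e)$ that appear on no neighbour of $e$; these colours are *available*. The *savings* of $e$ are defined by
$$|A(e)|=q-c(e)+\operatorname{sav}(e).\tag{2.1}$$
Savings are non-negative, and they never decrease when the colouring is extended.

An *$s$-colouring* is a partial colouring in which the coloured edges are exactly those of size greater than $s$. It is *$\theta$-flexible* if $|A(e)|\ge\theta q$ for every uncoloured edge $e$.

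We use the symmetric Lovász Local Lemma (see [16]) and the following form of the Chernoff bound. If $X$ is a sum of independent random variables with values in $[0,b]$, then
$$\mathbb P(X\ge x)\le2^{-x/b}\qquad\text{for all }x\ge6\,\mathbb EX.\tag{2.2}$$

## 3. Proof overview

The neighbours of an edge have total weight at most $q$. So if we colour in order of decreasing size, as in [4, 9], an edge of size $r$ has at most about $(1+1/r)q$ earlier neighbours. The idea we take from [11, 12] is to refine this order so that a dichotomy holds. Either an edge has few earlier neighbours, or it has many of nearly its own size, and then linearity forces many pairs of them to be disjoint. Disjoint edges can share a colour, which creates savings.

In [11, 12], a volume argument shows that the second outcome is essentially confined to one range of sizes. Under a local hypothesis this is false, since different parts of $\mathcal H$ can be dense at different sizes. We therefore pass through all sizes in bands. In each band we colour a few edges at random, and then colour the rest greedily in a suitable order.

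**Edges of size above about $q^{9/20}$.** Here no colours can be spared, so we use bands of relative width $\delta$. Edges of equal size are ordered by their numbers of available colours. Suppose that an edge of size $r$ has $r(r-1)+y$ earlier neighbours of size $r$. The last line of a projective plane has $y=0$. If $y\le r/2$, the edge can be coloured without any savings. Otherwise it needs savings of order $y/r$. We show that it then has at least $r^2y/5$ disjoint pairs of neighbours, which yield much more than this.

**Smaller edges, down to constant size.** The last narrow band leaves $\lambda^{-7}q$ available colours at every remaining edge. This allows us to switch to bands of the form $(s/8,s]$. Each of these leaves $\mu q$ available colours at every remaining edge, with $\mu$ absolute, so nothing deteriorates from one band to the next. This flexibility replaces the reserved set of colours in [12], which is chosen by a union bound over all edges.

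**Edges of bounded size.** These are coloured by a theorem of Kelly, Kühn and Osthus [14].

The random step is a variant of the naive colouring procedure of Molloy and Reed [16]. Our accounting of savings, and the device of colouring larger lists first, come from Kelly and Postle [15]. Faber and Harris [7] earlier combined a division by size with local sparsity.

## 4. Reordering large edges

The following two lemmas correspond to the two kinds of band.

**Lemma 4.1.** *Let $\rho\ge q^{9/20}/8$. Every $(1+\delta)\rho$-colouring extends to a $\rho$-colouring. If also $\rho\le q^{9/20}$, then the extension can be chosen to be $\lambda^{-7}$-flexible.*

**Lemma 4.2.** *Let $\lambda^{-7}\le\theta\le\mu$, and let $s$ be a multiple of $8$ with $\theta^{-5}\le s\le q^{9/20}$. Every $\theta$-flexible $s$-colouring extends to a $\mu$-flexible $(s/8)$-colouring.*

### 4.1. Weights

**Observation 4.3.** *Let $e$ be an edge.*

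*(i) $\sum_{f\in N(e)}w_e(f)\le n-|e|\le q$.*

*(ii) For $\rho>1$, every vertex lies in at most $q/(\rho-1)$ edges of size at least $\rho$.*

*(iii) Suppose that $|e|\le\rho'$ and that all members of $S\subseteq N(e)$ have size in $[\rho,\rho']$, where $\rho>1$. Then each member of $S$ meets at most $\rho'^2+q/(\rho-1)$ others.*

*(iv) If every coloured neighbour of $e$ has weight at least $w\ge1$, then $|A(e)|\ge(1-1/w)q$. Moreover, $|A(e)|$ is then at least the total weight of the uncoloured neighbours of $e$.*

*Proof.* Fix $v\in e$. The sets $f\setminus\{v\}$, over the edges $f\ne e$ containing $v$, are disjoint subsets of $N[v]\setminus e$. Summing over $v\in e$ gives (i). Similarly $\sum_{f\ni v}(|f|-1)\le n-1\le q$, which gives (ii).

For (iii), let $f,g\in S$ intersect. Either $g$ contains the common vertex of $e$ and $f$, or $g$ contains a vertex of $e\setminus f$ and a vertex of $f\setminus e$. The first kind is counted by (ii). In the second case the two vertices determine $g$.

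Finally, (iv) follows from (i) and $|A(e)|\ge q-c(e)$. ∎

Note that a neighbour larger than $e$ always has weight at least $1$.

### 4.2. Creating savings

Fix a partial colouring and a set $B$ of uncoloured edges. A *test* is a pair $(e,S)$, where $e$ is any edge, $S\subseteq N(e)\cap B$ and $|S|\le10q$. For distinct $f,g\in S$, put
$$\Gamma(f,g):=\big(A(f)\cap A(g)\cap A(e)\big)\ \cup\ \big((A(f)\cup A(g))\setminus A(e)\big).$$
Thus $|\Gamma(f,g)|\le2q$. The *value* of the test is
$$M(e,S):=\sum_{\{f,g\}\subseteq S,\ f\cap g=\varnothing}|\Gamma(f,g)|.$$
Values always refer to the colouring before it is extended.

**Lemma 4.4.** *Suppose that every edge of $B$ has at most $10q$ neighbours in $B$, and that we are given at most two tests $(e,S)$ for each edge $e$. Then the colouring can be extended to a set $U\subseteq B$ so that every given test satisfies the following.*

- **(S1)** $|S\cap U|\le|S|/16+\lambda^2$.
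- **(S2)** *If $M(e,S)\ge q^{2.1}$, then after the extension $\operatorname{sav}(e)\ge M(e,S)/(10^5q^2)$.*

*Proof.* In this proof $A(\cdot)$ refers to the given colouring. For each $f\in B$ and $\gamma\in A(f)$, independently *mark* $f$ with $\gamma$ with probability $\pi:=1/(100q)$. Process the colours one at a time in a fixed order. When $\gamma$ is processed, give it to every edge that is still uncoloured, is marked with $\gamma$, and has no neighbour marked with $\gamma$. The resulting colouring is proper. Let $U$ be the set of newly coloured edges.

Call an edge *active* if it has at least one mark. Edges are active independently, each with probability at most $1/100$, and all edges of $U$ are active. Fix a test $(e,S)$. By (2.2), (S1) fails with probability at most $2^{-\lambda^2}$.

Now suppose that $M:=M(e,S)\ge q^{2.1}$. Call a colour $\gamma$ *good* if either $\gamma\in A(e)$ and at least two members of $S$ receive it, or $\gamma\notin A(e)$ and at least one member of $S$ receives it. Each good colour increases $\operatorname{sav}(e)$ by at least one. Let $X_\gamma$ be the indicator that $\gamma$ is good. Let $P_\gamma$ be the set of disjoint pairs $\{f,g\}\subseteq S$ with $\gamma\in\Gamma(f,g)$ whose members are both uncoloured just before $\gamma$ is processed. This set is determined by the marks in earlier colours.

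**Claim 1.** *Conditional on the marks in earlier colours, $\gamma$ is good with probability at least $z_\gamma:=\pi^2|P_\gamma|/2$.*

*Proof of claim.* First let $\gamma\in A(e)$. For $\{f,g\}\in P_\gamma$, consider the event that $f$ and $g$ are the only edges of $S\cup N(f)\cup N(g)$ marked with $\gamma$. It makes $\gamma$ good, and its probability is at least $\pi^2(1-\pi)^{30q}\ge\pi^2/2$. These events are disjoint for different pairs.

Now let $\gamma\notin A(e)$, and let $Z$ be the set of currently uncoloured $f\in S$ with $\gamma\in A(f)$. Every pair in $P_\gamma$ contains a member of $Z$, so $|P_\gamma|\le10q|Z|$. For $f\in Z$, consider the event that $f$ is the only edge of $S\cup N(f)$ marked with $\gamma$. These events are disjoint, each makes $\gamma$ good, and each has probability at least $\pi/2$. Finally, $|Z|\pi/2\ge|P_\gamma|\pi/(20q)\ge z_\gamma$. ◆

**Claim 2.** *With probability at least $1-2^{-\lambda^2}$, we have $\sum_\gamma z_\gamma\ge z:=\pi^2M/4$.*

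*Proof of claim.* For $f\in S$, let $M_f$ be the contribution to $M$ of the pairs containing $f$. Then $M_f\le20q^2$ and $\sum_fM_f=2M$. Let $Y$ be the sum of $M_f$ over the active $f\in S$. Since $\mathbb EY\le M/50$, (2.2) gives
$$\mathbb P(Y\ge M/2)\le2^{-M/(40q^2)}\le2^{-\lambda^2}.$$
A disjoint pair of inactive edges $f,g$ belongs to $P_\gamma$ for every $\gamma\in\Gamma(f,g)$. Hence $\sum_\gamma|P_\gamma|\ge M-Y$, and the claim follows. ◆

By Claim 1, the conditional expectation of $\exp(-X_\gamma)$ is at most $1-0.6z_\gamma\le\exp(-0.6z_\gamma)$. Therefore
$$\mathbb E\exp\Big(0.6\sum_\gamma z_\gamma-\sum_\gamma X_\gamma\Big)\le1.$$
By Markov's inequality, the probability that $\sum z_\gamma\ge z$ and $\sum X_\gamma<0.4z$ is at most $\exp(-z/5)\le2^{-\lambda^2}$. Note that $0.4z=M/(10^5q^2)$.

Call the test *bad* if (S1) fails, or if $M\ge q^{2.1}$ and there are fewer than $0.4z$ good colours. We have shown that this has probability at most $3\cdot2^{-\lambda^2}$. It is determined by the marks on the members of $S$ and on their neighbours in $B$. Each edge $f$ lies in the set $S$ of at most $2|N(f)|\le q^3$ tests. So each bad event is mutually independent of all but at most $10q(10q+1)^2q^3\le q^7$ others. The Local Lemma gives an outcome with no bad test. ∎

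We need two lower bounds on the value of a test.

**Proposition 4.5.** *Let $(e,S)$ be a test.*

*(i) If $|A(f)|\ge|A(e)|$ for all $f\in S$, and $S$ contains $m$ disjoint pairs, then $M(e,S)\ge m|A(e)|/2$.*

*(ii) Let $0<\theta\le1$ and $\theta|S|\ge10$. If every $f\in S$ has $|A(f)|\ge\theta q$ and meets at most $\theta^2|S|/20$ other members of $S$, then $M(e,S)\ge\theta^2q|S|^2/20$.*

*Proof.* (i) Let $f,g\in S$, and put $x:=|A(f)\setminus A(e)|$ and $x':=|A(g)\setminus A(e)|$. If $\max\{x,x'\}\ge|A(e)|/2$, then $|\Gamma(f,g)|\ge|A(e)|/2$. Otherwise, we use that $|A(e)\setminus A(f)|\le x$ and $|A(e)\setminus A(g)|\le x'$ to get
$$|\Gamma(f,g)|\ge|A(e)|-x-x'+\max\{x,x'\}\ge|A(e)|/2.$$

(ii) Let $n_\gamma$ be the number of $f\in S$ with $\gamma\in A(f)$, so that $\sum_\gamma n_\gamma\ge\theta q|S|$. Let $M'$ be the sum of $|\Gamma(f,g)|$ over all pairs in $S$, disjoint or not. A colour in $A(e)$ contributes $\binom{n_\gamma}2$ to $M'$. Any other colour contributes at least $n_\gamma(|S|-1)/2$.

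If the colours outside $A(e)$ account for at least half of $\sum n_\gamma$, then $M'\ge\theta q|S|(|S|-1)/4$. Otherwise, convexity and $|A(e)|\le q$ give
$$M'\ge\frac{\theta q|S|}4\Big(\frac{\theta|S|}2-1\Big).$$
In both cases $M'\ge\theta^2q|S|^2/10$. There are at most $\theta^2|S|^2/40$ intersecting pairs, and each contributes at most $2q$. ∎

### 4.3. Proof of Lemma 4.2

Let $B$ be the set of edges with size in $(s/8,s]$, and write $A_0(\cdot)$ for the available colours under the given $s$-colouring. If $e,f\in B$ intersect, then $w_e(f)\ge1/8$. So each edge of $B$ has at most $8q$ neighbours in $B$.

Order $B$ by decreasing size, breaking ties arbitrarily. For $e\in B$, let $S(e)$ and $T(e)$ be the sets of its earlier and later neighbours in $B$. For $|e|\le s/8$, let $S'(e)$ be the set of neighbours of $e$ with size in $(s/8,s/2]$. These have weight at least $1$, so $|S'(e)|\le q$. Apply Lemma 4.4 to the tests $(e,S(e))$, $(e,T(e))$ and $(e,S'(e))$. By Observation 4.3(iii),
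$$\text{each member of }S(e)\text{ or }S'(e)\text{ meets at most }s^2+8q/s\le\theta^3q/80\text{ other members of that set.}\tag{4.1}$$

We colour the remaining edges of $B$ greedily in the chosen order. Consider $e\in B$ at its turn, and write $r:=|e|$, $S:=S(e)$ and $T:=T(e)$. By (S1), at most $|S|+|T|/16+\lambda^2$ of its neighbours in $B$ are coloured.

Suppose first that $|S|\le\theta q/4$. By flexibility and Observation 4.3(iv), we have $|A_0(e)|\ge\max\{\theta q,|T|/8\}$. Hence
$$|A(e)|\ge|A_0(e)|/2-\theta q/4-\lambda^2>0.$$

Now suppose that $|S|>\theta q/4$. If $e$ has $b$ neighbours of size greater than $s$, then Observation 4.3(i) gives $b+(1-1/r)|S|+|T|/8\le q$. In particular $|S|\le2q$, and
$$c(e)\le q+|S|/r+\lambda^2\le q+16\theta^5q+\lambda^2.$$
By (4.1) and Proposition 4.5(ii), we have $M(e,S)\ge\theta^4q^3/320\ge q^{2.1}$. Since $\theta\le10^{-9}$, (S2) yields
$$\operatorname{sav}(e)\ge\frac{\theta^4q}{3.2\cdot10^7}>16\theta^5q+\lambda^2.$$
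So $A(e)\ne\varnothing$ by (2.1). We thus obtain an $(s/8)$-colouring.

It remains to check flexibility. Let $|e|\le s/8$. All coloured neighbours of $e$ have weight at least $1$, so $c(e)\le q$. Those of size greater than $s/2$ have weight at least $4$, so there are at most $q/4$ of them. If $|S'(e)|\le q/4$, it follows that $|A(e)|\ge q/2$.

Suppose instead that $|S'(e)|>q/4$. Every $f\in S'(e)$ has $|A_0(f)|\ge q/2$, by Observation 4.3(iv) with $w=2$. By (4.1), Proposition 4.5(ii) applies with $1/2$ in place of $\theta$, and gives $M(e,S'(e))\ge q^3/1280$. Hence
$$|A(e)|\ge\operatorname{sav}(e)\ge\frac{q}{1.28\cdot10^8}\ge\mu q.\qquad∎$$

## 5. The extremal case

In this section we prove Lemma 4.1. The following count shows that, once an edge has more neighbours of its own size than a line of a projective plane does, many pairs of them are disjoint.

**Proposition 5.1.** *Let $e$ be an edge of size $r\ge q^{9/20}/8$. Let $S$ be a set of $r(r-1)+y$ neighbours of $e$, all of size $r$, where $y>0$. Then $S$ contains at least $r^2y/5$ disjoint pairs.*

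*Proof.* Put $a:=|S|$. For $u\in e$, let $a_u$ be the number of members of $S$ containing $u$. Then $\sum_ua_u=a$, and $a_u\le q/(r-1)\le a/2$ by Observation 4.3(ii).

Let $f\in S$ with $u\notin f$. A member of $S$ containing $u$ can meet $f$ only in one of the $r-1$ vertices of $f\setminus e$. Each of these vertices lies in at most one edge with $u$. So $f$ is disjoint from at least $a_u-(r-1)$ of the members of $S$ containing $u$. The number of ordered disjoint pairs is therefore at least
$$\sum_{u\in e}(a-a_u)\max\{0,\,a_u-(r-1)\}\ge\frac a2\sum_{u\in e}\big(a_u-(r-1)\big)=\frac{ay}2.$$
Since $a\ge4r^2/5$, the result follows. ∎

*Proof of Lemma 4.1.* Let $B$ be the set of edges with size in $(\rho,(1+\delta)\rho]$, and write $A_0(\cdot)$ for the available colours under the given colouring. If $e,f\in B$ intersect, then
$$w_e(f)\ge\frac{\rho-1}{(1+\delta)\rho}\ge1-2\delta.\tag{5.1}$$
In particular, each edge of $B$ has at most $2q$ neighbours in $B$.

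Order $B$ by decreasing size. Order edges of equal size by decreasing $|A_0(\cdot)|$, breaking any remaining ties arbitrarily. For $e\in B$, let $S(e)$ be the set of earlier neighbours *of the same size as $e$*, and let $T(e)$ be the set of all later neighbours in $B$. For $|e|\le\rho$, let $S'(e)$ be the set of neighbours of $e$ with size in $(\rho,(1+\delta/2)\rho]$, so that $|S'(e)|\le q$. Apply Lemma 4.4 to the tests $(e,S(e))$, $(e,T(e))$ and $(e,S'(e))$, obtaining a set $U$.

**Claim 1.** *The edges of $B\setminus U$ can be coloured greedily in the chosen order.*

*Proof of claim.* Consider such an edge $e$ at its turn. Let $r:=|e|$, and let $b$ be the number of larger neighbours of $e$. Put
$$a:=|S(e)|,\qquad y:=a-r(r-1),\qquad \tau:=|T(e)|,\qquad \tau':=|T(e)\cap U|.$$
Then $c(e)\le b+a+\tau'$. By Observation 4.3(i) and (5.1),
$$b+(1-1/r)a+(1-2\delta)\tau\le n-r.$$
Since $a/r=r-1+y/r$, these two inequalities give
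$$c(e)\le n-1+\frac yr+\xi,\qquad\text{where }\xi:=\tau'-(1-2\delta)\tau.\tag{5.2}$$
If $\tau\ge2\lambda^2$, then $\tau'\le9\tau/16$ by (S1), so $\xi\le-\tau/3\le-2$. If $\tau<2\lambda^2$, then $\xi\le2\delta\tau\le4/\lambda\le1/4$.

Suppose first that $y\le r/2$. We show that $c(e)<q$. Under (A1), this is immediate from (5.2), since $n=q$ and $\xi\le1/4$. Under (A2), it follows from (5.2) if $\tau\ge2\lambda^2$. Under (A2) with $\tau<2\lambda^2$, we have $b=0$, so
$$c(e)\le a+\tau\le r^2-r/2+2\lambda^2<r^2-1\le q.$$

Now suppose that $y>r/2$. Then (5.2) gives $c(e)<q+2y/r$. By Observation 4.3(iv),
$$|A_0(e)|\ge(1-1/r)a\ge r^2/2.$$
By the choice of the order, every $f\in S(e)$ has $|A_0(f)|\ge|A_0(e)|$. Propositions 5.1 and 4.5(i) therefore give
$$M(e,S(e))\ge\frac{r^4y}{20}\ge\frac{r^5}{40}\ge q^{2.1},$$
where we used $r^5\ge q^{9/4}/8^5$. Hence, by (S2),
$$\operatorname{sav}(e)\ge\frac{r^5}{2\cdot10^6q^2}\cdot\frac yr\ge\frac{2y}r.$$
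In both cases $A(e)\ne\varnothing$ by (2.1). ◆

**Claim 2.** *If $\rho\le q^{9/20}$, then the resulting $\rho$-colouring is $\lambda^{-7}$-flexible.*

*Proof of claim.* Let $|e|\le\rho$ and put $S':=S'(e)$. All coloured neighbours of $e$ have weight at least $1$, so $c(e)\le q$. Those outside $S'$ have weight at least $1+\delta/2-1/\rho\ge1+\delta/3$. If $|S'|\le q/2$, then
$$c(e)\le|S'|+(1-\delta/4)(q-|S'|)\le q-\delta q/8,$$
which suffices.

Suppose instead that $|S'|>q/2$, and let $f\in S'$. Under the original colouring, every coloured neighbour of $f$ had weight at least
$$\frac{(1+\delta)\rho-1}{(1+\delta/2)\rho}\ge1+\delta/3.$$
So $|A_0(f)|\ge\delta q/4$ by Observation 4.3(iv). By Observation 4.3(iii), $f$ meets at most $4\rho^2+q/(\rho-1)\le5q^{9/10}$ other members of $S'$. Thus Proposition 4.5(ii) applies with $\theta=\delta/4$, and gives $M(e,S')\ge\delta^2q^3/1280\ge q^{2.1}$. By (2.1) and (S2),
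$$|A(e)|\ge\operatorname{sav}(e)\ge\frac{\delta^2q}{1.28\cdot10^8}\ge\lambda^{-7}q.\qquad◆$$

The two claims prove the lemma. ∎

## 6. Proofs of Theorems 1.2, 1.3 and 1.5

### 6.1. Colouring edges of bounded size

We use the following colour-degree version of Kahn's theorem [10]. It is the case of [14, Theorem 1.3] in which the nearly disjoint graphs are the cliques formed by the edges through each vertex.

**Theorem 6.1** (Kelly, Kühn and Osthus [14]). *For all $k,\eta>0$, the following holds for sufficiently large $D$. Let $\mathcal H$ be a linear hypergraph of rank at most $k$ whose edges have lists of size at least $(1+\eta)D$. Suppose that for every vertex $v$ and colour $\gamma$, at most $D$ edges containing $v$ have $\gamma$ in their lists. Then $\mathcal H$ can be properly edge-coloured from these lists.*

A routine thinning argument allows lists of unequal sizes. Weighted statements of this kind also appear in [2].

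**Corollary 6.2.** *For all $k\ge1$ and $0<\eta<1$, the following holds for sufficiently large $q$. Let $\mathcal H$ be a linear hypergraph of rank at most $k$ with lists $A(e)$ satisfying $\mu q\le|A(e)|\le q$. If $\sum_{e\ni v}1/|A(e)|\le1-\eta$ for every vertex $v$, then $\mathcal H$ can be properly edge-coloured from these lists.*

*Proof.* For each edge $e$, keep each colour of $A(e)$ independently with probability $\mu q/|A(e)|$. The expected size of each new list is $\mu q$. For a vertex $v$ and a colour $\gamma$, the expected number of edges at $v$ that keep $\gamma$ is at most $(1-\eta)\mu q$.

The hypothesis implies $\Delta(\mathcal H)\le q$, so each of these quantities is a sum of at most $q$ independent indicators. By Hoeffding's inequality, it deviates from its mean by more than $q^{2/3}$ with probability at most $2\exp(-2q^{1/3})$. Each indicator occurs in at most $k+1$ of the sums. By the Local Lemma, there is an outcome with no such deviation.

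Put $D:=(1-\eta)\mu q+q^{2/3}$. The new lists have size at least $\mu q-q^{2/3}\ge(1+\eta)D$, so Theorem 6.1 applies. ∎

### 6.2. Completing the proofs

**Lemma 6.3.** *Let $0<\varepsilon<1$, and let $q$ be sufficiently large in terms of $\varepsilon$. If $(\mathcal H,q)$ is admissible and $\Delta(\mathcal H)\le(1-\varepsilon)q$, then $\chi'_\ell(\mathcal H)\le q$.*

*Proof.* Fix lists of size $q$. Let $k$ be the least power of $8$ with $k\ge\max\{\mu^{-5},16/(\varepsilon^2\mu)\}$. Let $s$ be the largest power of $8$ with $s\le q^{9/20}$. As $q$ is large, we have $s\ge8k$ and $s\ge\lambda^{35}$.

Choose $j\ge1$ with $(1+\delta)^js\ge q+1$. No edge is larger than this, so the empty colouring is a $(1+\delta)^js$-colouring. Apply Lemma 4.1 with $\rho=(1+\delta)^is$ for $i=j-1,\dots,0$. This gives a $\lambda^{-7}$-flexible $s$-colouring.

Next apply Lemma 4.2 once with $\theta=\lambda^{-7}$, and then repeatedly with $\theta=\mu$, until we reach a $\mu$-flexible $k$-colouring.

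Let $\mathcal H'$ consist of the uncoloured edges, which have size at most $k$. Every coloured neighbour of $e\in\mathcal H'$ has weight at least $k/|e|$. By flexibility and Observation 4.3(iv),
$$|A(e)|\ge\max\{\mu,\ 1-|e|/k\}\,q.$$
Fix a vertex $v$. It lies in at most $(1-\varepsilon)q$ edges of size at most $\varepsilon k/2$, and each of these has at least $(1-\varepsilon/2)q$ available colours. By Observation 4.3(ii), it lies in at most $4q/(\varepsilon k)$ larger edges. Consequently
$$\sum_{e\in\mathcal H',\ v\in e}\frac1{|A(e)|}\le\frac{1-\varepsilon}{1-\varepsilon/2}+\frac4{\varepsilon k\mu}\le1-\frac\varepsilon4.$$
Corollary 6.2 now colours $\mathcal H'$ from its available colours. ∎

*Proof of Theorem 1.3.* We may assume that $\varepsilon<1$. The pair $(\mathcal H,q)$ satisfies (A1), so Lemma 6.3 applies. ∎

*Proof of Theorem 1.2.* If every edge has size at least three, then $\Delta(\mathcal H)\le q(\mathcal H)/2$, and we apply Theorem 1.3 with $\varepsilon=1/2$. Otherwise $\mathcal H$ is $2$-uniform, and the statement is Vizing's theorem. ∎

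*Proof of Theorem 1.5.* Enlarge every edge to size $r$ by adding new vertices of degree one. This preserves linearity, the line graph and the bound on the maximum degree. Put $q:=(r-1)D$. Then $q(\mathcal H)\le q+1$ and $\Delta(\mathcal H)\le q/2$. Since $D\ge r+1$, we also have $q\ge r^2-1$. Thus (A2) holds, and Lemma 6.3 applies with $\varepsilon=1/2$. ∎

## 7. Extremal uniform hypergraphs: Proof of Corollary 1.6

Put $D:=\Delta(\mathcal H)$. Then $q(\mathcal H)=(r-1)D+1$, and $\chi'_\ell(\mathcal H)\le q(\mathcal H)$ by Theorem 1.3. If $D=r$ and some component is a projective plane of order $r-1$, then that component has $q(\mathcal H)$ pairwise intersecting edges, so equality holds.

Conversely, suppose that $\chi'_\ell(\mathcal H)=q(\mathcal H)$. Theorem 1.5 rules out $D>r$. The line graph has maximum degree at most $r(D-1)$. If $D<r$, this is less than $(r-1)D$, so greedy colouring rules out this case too. Hence $D=r$.

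The list version of Brooks' theorem [13] states that a graph of maximum degree at most $d$, where $d\ge3$, has list chromatic number at most $d$ unless some component is $K_{d+1}$. Apply it to the line graph with $d=r(r-1)$. We obtain a component of $\mathcal H$ with $r^2-r+1$ pairwise intersecting edges.

Each of these edges meets $r(r-1)$ others, so every vertex of the component has degree exactly $r$. The component therefore has $r^2-r+1$ vertices. Its edges cover
$$(r^2-r+1)\binom r2=\binom{r^2-r+1}2$$
distinct pairs, so every pair of its vertices lies in an edge. It is thus a projective plane of order $r-1$. ∎
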